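\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\def\BQ{\mathbf{Q}}
\def\BZ{\mathbf{Z}}
\def\BF{\mathbf{F}}
\def\BP{\mathbf{P}}
\def\CC{\mathcal{C}}
\def\CV{\mathcal{V}}
\def\CJ{\mathcal{J}}
\def\ur{\mathrm{ur}}
\def\rd{\mathrm{d}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{A generalization of Kummer's theorem on the Fermat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study algebraic points of low degree on the Fermat curve of regular prime exponent $p$. We show that the Galois orbit of a non-trivial point of degree at most $(p-2)/3$ is stable under all permutations of the coordinates. As a consequence, Fermat's Last Theorem for the exponent $p$ holds over every number field whose degree is at most $(p-2)/3$ and is not divisible by $6$.
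\end{abstract}

\section{Introduction}

Let $p\geq 5$ be a prime, and let $X$ be the Fermat curve
\begin{equation}\label{eq:fermat}
x^p+y^p+z^p=0 .
\end{equation}
It contains the five \emph{trivial points}
$$(0:1:-1),\quad (1:0:-1),\quad (1:-1:0),\quad (1:\rho:\rho^2),\quad (1:\rho^2:\rho),$$
where $\rho$ is a primitive cube root of unity. In 1850 Kummer \cite{Kum} proved that all rational points of $X$ are trivial when $p$ is \emph{regular}, i.e. prime to the class number of $\BQ(\mu_p)$.

We are concerned with the solutions of (\ref{eq:fermat}) in all number fields of a given degree at once. Debarre and Klassen \cite{DK} deduced from a theorem of Faltings that, for $p\geq 7$, the curve $X$ has only finitely many points of degree at most $p-2$. Their proof does not locate these points. A well-known conjecture, which goes back to \cite{DK,KT}, predicts that they all lie on the line $x+y+z=0$. The basic evidence is the following result of Gross and Rohrlich.

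\begin{thm}\label{thm:GR} $($\cite{GR}$)$ If $p=5$, $7$ or $11$, then every point of $X$ of degree at most $(p-1)/2$ is trivial.
\end{thm}

Theorem \ref{thm:GR} was refined by Klassen and Tzermias \cite{KT} for $p=5$ and by Tzermias \cite{Tz} for $p=7$; see also \cite{MT}. These works treat particular exponents, and use quotients of the Jacobian of $X$ with small Mordell--Weil rank. In another direction, one may fix the number field. Kummer's method was extended to quadratic fields by Hao and Parry \cite{HP}, under conditions on the field. The modular method applies to many fields once the exponent is large in terms of the field; see \cite{FS} and the survey \cite{KS}.

Our main result applies to every regular prime, and to all points whose degree is below a linear function of $p$. Put
$$\phi(u)=\frac{(1+u)^p-1-u^p}{p}\in\BZ[u].$$

\begin{thm}\label{thm:main}
Let $p\geq 5$ be a regular prime. Suppose that $P$ is a non-trivial algebraic point of $X$ whose degree $d=[\BQ(P):\BQ]$ satisfies $d\leq (p-2)/3$.
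\begin{enumerate}
\item[$(a)$] Every point obtained from $P$ by permuting the coordinates is a Galois conjugate of $P$. The resulting action of $S_3$ on the field $\BQ(P)$ is faithful. In particular $6$ divides $d$.
\item[$(b)$] Some residue field of $\BQ(P)$ above $p$ contains a root $u$ of $\phi$ with $u(u+1)(u^2+u+1)\neq 0$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:main}
Let $p\geq 5$ be a regular prime and $K$ a number field with $[K:\BQ]\leq (p-2)/3$. Assume that $[K:\BQ]$ is not divisible by $6$, or that $K$ is abelian over $\BQ$, or that $K$ has no subfields other than $\BQ$ and $K$. Then every point of $X(K)$ is trivial.
\end{cor}

For example, if $p\geq 17$ is regular, then (\ref{eq:fermat}) has only trivial solutions in every number field of degree at most $5$. Nothing is assumed about the signature of $K$, its class number, or the way $p$ decomposes in it.

Thus, for regular $p$, the conjecture of Debarre and Klassen holds in every degree $d\leq (p-2)/3$ with $6\nmid d$. We do not prove the whole conjecture. We say nothing about irregular primes or about larger degrees, and we do not exclude the symmetric points described in Theorem \ref{thm:main}. We do show that such a Galois orbit is determined by its reduction modulo $p$ (Theorem \ref{thm:inj}).

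The closest earlier work is that of McCallum \cite{Mc92,Mc94}. He applied the method of Chabauty and Coleman \cite{Col} to the quotients of $X$ studied by Faddeev \cite{Fad}, and obtained in this way the second case of Fermat's Last Theorem over $\BQ$ for regular primes. We use the same curves and the same kind of $p$-adic integrals. The idea of treating points of degree $d$ by a formal immersion on a symmetric power is taken from Kamienny \cite{Kam}; see also \cite{Sik}. On each of the $p-2$ quotients we single out one explicit differential, whose primitive is an Artin--Schreier polynomial modulo $p$. The main point is that, on every residue class, the Taylor coefficients of this differential are rational functions of the parameter $s\in\BF_p$ which indexes the quotient. Hence an infinitesimal deformation of a divisor on $X$ gives a differential form on the $s$-line, and we can count its zeros and poles.

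The paper is arranged as follows. In Section \ref{sec:quot} we recall the quotients of $X$ and compute their abelian integrals modulo $p$. In Section \ref{sec:div} we use the regularity of $p$ to obtain a congruence for the rational points of their Jacobians. Section \ref{sec:exp} contains the Taylor expansions on $X$, and in Section \ref{sec:inj} we use them to prove that reduction modulo $p$ is injective on rational divisors of low degree. In Section \ref{sec:sym} we show that the reduction of a Galois orbit is symmetric away from three points. Theorem \ref{thm:main} is deduced from these two results in Section \ref{sec:main}.

\section*{Notations}

Fix an embedding $\overline{\BQ}\subset\overline{\BQ}_p$. Let $v$ be the valuation on $\overline{\BQ}_p$ with $v(p)=1$, and let $k=\overline{\BF}_p$ be the residue field. Let $\BQ_p^{\ur}$ be the maximal unramified extension of $\BQ_p$, $W$ its ring of integers and $\sigma$ its Frobenius automorphism. Let $\zeta$ be a primitive $p$th root of unity. A bar over a point, a divisor or a function denotes reduction. Divisors are formal sums of geometric points, and a function is extended to divisors additively.

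The points of $X(\overline{\BQ}_p)$ reduce to points of the line $x+y+z=0$ over $k$. We identify this line with $\BP^1$ by the coordinate $u=y/x$. The group $S_3$ acts on $X$ and on this line; the transpositions $(x\,y)$ and $(y\,z)$ act by $u\mapsto 1/u$ and $u\mapsto -1-u$. The first three trivial points reduce to $u=\infty,0,-1$. We denote them by $c_\infty,c_0,c_{-1}$, and put
$$\Sigma=\{\infty,0,-1\}.$$
We identify $\{1,\cdots,p-2\}$ with $\BP^1(\BF_p)\setminus\Sigma$.

If $J$ is the Jacobian of a curve over $\BQ_p$, $\omega$ a holomorphic differential on the curve and $R\in J(\overline{\BQ}_p)$, then $\int_R\omega$ denotes the value of $\omega$ on the $p$-adic logarithm of $R$. It is additive in $R$, and it vanishes for all $\omega$ if and only if $R$ is torsion.

\section{Quotients of the Fermat curve}\label{sec:quot}

In this section and the next one we fix $s\in\{1,\cdots,p-2\}$.

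\subsection{The curves $C_s$}

We recall some standard facts; see \cite{Fad,GR}. Let $C_s$ be the smooth projective curve over $\BQ$ with affine equation
$$Y^p=a(1-a)^s ,$$
and let $J_s$ be its Jacobian. The genus of $C_s$ is $g=(p-1)/2$. In the chart $z=-1$ the equation of $X$ is $x^p+y^p=1$, and there is a morphism
$$\pi_s:X\rightarrow C_s,\qquad a=x^p,\quad Y=xy^s .$$

For $1\leq i\leq p-1$ write $si=pq+j$ with $1\leq j\leq p-1$. The letters $q$ and $j$ will always be related to $i$ in this way. Let $I_s$ be the set of those $i$ with $i+j<p$. The differentials
$$\omega_i=\frac{Y^i}{(1-a)^q}\cdot\frac{\rd a}{p\,a(1-a)}\qquad (i\in I_s)$$
form a basis of $H^0(C_s,\Omega^1)$, and
\begin{equation}\label{eq:pullback}
\pi_s^*\omega_i=x^{i-1}y^{j-p}\,\rd x .
\end{equation}
The differential that interests us is
\begin{equation}\label{eq:eta}
\eta_s=\frac{1}{s+1}\sum_{i\in I_s} i\binom{i+j}{i}\,\omega_i .
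\end{equation}

\subsection{An integral model}

Let $\CC$ be the normalization of the $a$-line $\BP^1_{\BZ_p}$ in the function field of $C_s$ over $\BQ_p$. Let $\CV$ be the open subscheme obtained by removing the points of the special fibre where $(s+1)a=1$.

\begin{lem}\label{lem:model}
The scheme $\CV$ is smooth over $\BZ_p$, and $Y$ is an \'etale coordinate at the points of its special fibre where $a\neq 1,\infty$. The special fibre of $\CC$ is irreducible. Its normalization is a projective line with a coordinate $\xi$ such that
$$a=\xi^p,\qquad Y=\xi(1-\xi)^s .$$
The complement of $\CV$ in $\CC$ is a single point $w$, and the special fibre of $\CV$ is $\mathrm{Spec}\,\BF_p[G]$, where
$$G=\frac{\xi}{1-(s+1)\xi}.$$
\end{lem}

\begin{proof}
The derivative of $a(1-a)^s$ is $(1-a)^{s-1}(1-(s+1)a)$. So the affine equation of $C_s$ is smooth, with \'etale coordinate $Y$, at the points of the special fibre where $a\neq 1,\ 1/(s+1)$. As $s$ and $s+1$ are prime to $p$, the function field is also generated by a $p$th root of $(1-a)a^{s'}$, and by a $p$th root of $a^{-1}(1-a^{-1})^{s''}$, for suitable integers $s',s''$. These equations are smooth at $a=1$ and at $a=\infty$ respectively. Hence $\CV$ is smooth.

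The special fibre of $\CV$ is therefore the normalization of $\BP^1\setminus\{1/(s+1)\}$ in the purely inseparable extension $\BF_p(a,Y)=\BF_p(a^{1/p})$ of $\BF_p(a)$. It is dense in the special fibre of $\CC$, since $\CC$ is finite and flat over $\BP^1_{\BZ_p}$. Taking $\xi=a^{1/p}$ we get the remaining assertions.
\end{proof}

By Lemma \ref{lem:model} the $p$-adic completion of $\CV$ is $\mathrm{Spf}\,\BZ_p\langle\theta\rangle$, where $\theta$ is a lifting of $G$. Its generic fibre is a closed disc $V\subset C_s$. Let $O\in V(\BQ_p)$ be the point $a=Y=0$.

If $P\in X(\overline{\BQ}_p)$ reduces to $u$, then $\pi_s(P)$ reduces to $\xi=1/(1+u)$. So we may also use $u=(1-\xi)/\xi$ as a coordinate on the special fibre. Then $\pi_s(P)$ lies in $V$ if and only if $u\neq s$, and a direct computation gives
\begin{equation}\label{eq:G-u}
G=\frac{1}{u-s},\qquad Y\frac{\rd}{\rd Y}=-\frac{u(1+u)}{u-s}\,\frac{\rd}{\rd u}.
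\end{equation}

\subsection{Abelian integrals modulo $p$}

For a point $Q$ of $V$ put
$$\Phi_i(Q)=\int_{Q-O}\omega_i\quad (i\in I_s),\qquad H(Q)=\int_{Q-O}\eta_s .$$

\begin{prop}\label{prop:AS}
The functions $\Phi_i$ and $H$ belong to $\BZ_p\langle\theta\rangle$. The differentials $\rd\overline{\Phi}_i$ $(i\in I_s)$ are linearly independent over $k$, and
$$\overline{H}=G-G^p .$$
\end{prop}

\begin{proof}
We first show that $\Phi_i\in\BQ_p\langle\theta\rangle$. Let $\CJ$ be the N\'eron model of $J_s$ over $\BZ_p$ (see \cite{BLR}). As $\CV$ is smooth, the map $Q\mapsto [Q-O]$ extends to a morphism $\iota:\CV\rightarrow\CJ$. Any morphism from the affine line to a semi-abelian variety is constant. So $\iota$ maps the special fibre of $\CV$ into the unipotent part of the special fibre of $\CJ$, which is killed by some power $p^m$. The formal group coordinates of $p^m\iota$ then lie in $p\BZ_p\langle\theta\rangle$, where the formal logarithm converges. This proves our claim.

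Next we expand $\Phi_i$ at $O$. Let $b(Z)\in Z\BZ[[Z]]$ be the solution of $b(1-b)^s=Z$. We have
$$\frac{1}{1-(s+1)b}\cdot\frac{\rd Z}{Z}=\frac{\rd b}{b(1-b)} .$$
Multiplying by $(1-b)^{-q}Z^{-n}$ and taking residues we obtain, for any integer $q\geq 0$,
\begin{equation}\label{eq:lagrange}
\frac{(1-b)^{-q}}{1-(s+1)b}=\sum_{n\geq 0}\binom{(s+1)n+q}{n}Z^n .
\end{equation}
Near $O$ we have $a=b(Y^p)$ and
$$\omega_i=\frac{Y^i(1-a)^{-q}}{1-(s+1)a}\cdot\frac{\rd Y}{Y}.$$
Hence
\begin{equation}\label{eq:Phi}
\Phi_i=\sum_{n\geq 0}\binom{(s+1)n+q}{n}\frac{Y^{i+pn}}{i+pn}\ \in\ \BZ_p[[Y]] .
\end{equation}
The expansion map $\BF_p[G]\rightarrow\BF_p[[Y]]$ is injective, so $\Phi_i\in\BZ_p\langle\theta\rangle$, and the same follows for $H$. The differentials $\rd\overline{\Phi}_i$ are independent because their orders $i-1$ at $\overline{O}$ are distinct.

On the special fibre we have $\xi=b(Y)$. By (\ref{eq:lagrange}) the function $F=1+(s+1)G=1/(1-(s+1)\xi)$ has the expansion $\sum_m f_mY^m$ with $f_m=\binom{m+sm}{m}$. If $m=i+pn$ with $1\leq i\leq p-1$, then $sm=j+p(q+sn)$. So Lucas' congruence gives, in $\BF_p$,
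$$f_{pn}=f_n,\qquad
f_{i+pn}=\begin{cases}\displaystyle\binom{i+j}{i}\binom{(s+1)n+q}{n} & \text{if } i\in I_s,\\[2mm] 0 & \text{otherwise}.\end{cases}$$
Comparing with (\ref{eq:Phi}) we get
$$(s+1)(G-G^p)=F-F^p=\sum_{p\nmid m}f_mY^m=\sum_{i\in I_s} i\binom{i+j}{i}\overline{\Phi}_i=(s+1)\overline{H}. \qedhere$$
\end{proof}

\section{A congruence for rational points of $J_s$}\label{sec:div}

\subsection{Divisors on the disc}

For a divisor $B$ of degree $0$ supported on $V$ put $h(B)=G(\overline{B})\in k$. By Proposition \ref{prop:AS},
\begin{equation}\label{eq:h}
\int_B\eta_s \quad\text{is integral and reduces to}\quad h(B)-h(B)^p .
\end{equation}

\begin{lem}\label{lem:h}
If $B$ is a principal divisor supported on $V(\BQ_p^{\ur})$, then $h(B)=0$.
\end{lem}

\begin{proof}
We work over $W$; the scheme $\CC_W$ is normal. Write $B=\mathrm{div}(f)$. Multiplying $f$ by a power of $p$, we may assume that it is a unit at the generic point of the special fibre. The divisor of $f$ on $\CC_W$ is then the closure of $B$, which does not contain $w$. So $f$ is a unit at $w$, and $\overline{B}=\mathrm{div}(\bar f)$. If $\bar f$ is constant there is nothing to prove.

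Otherwise, consider $\bar f$ as a finite map from the $\xi$-line to $\BP^1$, and let $t$ be the trace of $G$ along this map. It is a rational function, regular away from $f(w)$. Take $\lambda\in W$ with $\bar\lambda\neq f(w)$. Then $f-\lambda$ is also a unit at $w$. So $B_\lambda=\mathrm{div}(f-\lambda)$ is supported on $V$, and $h(B_\lambda)=t(\bar\lambda)-t(\infty)$. As $B_\lambda$ is principal, (\ref{eq:h}) shows that $h(B_\lambda)\in\BF_p$. Thus $t$ takes finitely many values, and so it is constant. Taking $\lambda=0$ we get $h(B)=0$.
\end{proof}

\begin{lem}\label{lem:surj}
For any $(\ell_i)_{i\in I_s}\in\BZ_p^{\,g}$ there exists a divisor $B$ of degree $0$ supported on $V(\BQ_p^{\ur})$ such that $\int_B\omega_i=\ell_i$ for all $i\in I_s$.
\end{lem}

\begin{proof}
Write $\Phi=(\Phi_i)_{i\in I_s}$. The image of $\overline{\Phi}:\mathbf{A}^1\rightarrow\mathbf{G}_a^g$ is irreducible and contains $0$, so it generates a closed connected subgroup of $k^g$. Suppose that this subgroup is proper. Then it is killed by a non-zero additive polynomial $\sum_{i,n}\gamma_{i,n}X_i^{p^n}$. Extracting $p$th roots, we may assume that some $\gamma_{i,0}$ is non-zero. Differentiating we get $\sum_i\gamma_{i,0}\,\rd\overline{\Phi}_i=0$, which contradicts Proposition \ref{prop:AS}. Hence there is a divisor $B_0$ of degree $0$ supported on $V(\BQ_p^{\ur})$ with $\Phi(B_0)\equiv(\ell_i)_i$ modulo $p$.

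As the $\rd\overline{\Phi}_i$ are independent, there are $Q_1,\cdots,Q_g\in V(\BQ_p^{\ur})$ such that $\det\big(\frac{\rd\Phi_i}{\rd\theta}(Q_n)\big)_{i,n}$ is a unit. We apply Hensel's lemma over a finite unramified extension over which $B_0$ and the $Q_n$ are defined. It gives points $Q'_n\equiv Q_n$ such that $\sum_n(\Phi(Q'_n)-\Phi(Q_n))=(\ell_i)_i-\Phi(B_0)$. Take $B=B_0+\sum_n(Q'_n-Q_n)$.
\end{proof}

\subsection{The regularity of $p$}

From now on we assume that $p$ is regular.

\begin{lem}\label{lem:sat}
If $R\in J_s(\BQ_p^{\ur})$ and $p^nR\in J_s(\BQ)$ for some $n\geq 0$, then $R\in J_s(\BQ)$.
\end{lem}

\begin{proof}
Let $M$ be the maximal pro-$p$ extension of $\BQ(\zeta)$ unramified outside $p$. It is Galois over $\BQ$. If an inertia group at $p$ were a proper subgroup of the pro-$p$ group $\mathrm{Gal}(M/\BQ(\zeta))$, it would lie in a normal subgroup of index $p$. Since $\BQ(\zeta)$ has only one prime above $p$, this would give an everywhere unramified cyclic extension of $\BQ(\zeta)$ of degree $p$, contrary to the regularity of $p$. Hence $\mathrm{Gal}(M/\BQ)$ is equal to its inertia group at $p$.

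The Tate module $T_pJ_s$ is free of rank $1$ over $\BZ_p[\zeta]$, where $\zeta$ acts through $Y\mapsto\zeta Y$. The group $J_s[1-\zeta]$ has order $p$. It is generated by the difference of the points $a=0$ and $a=\infty$, which is rational. So the absolute Galois group of $\BQ(\zeta)$ acts on $T_pJ_s$ through the pro-$p$ group $1+(1-\zeta)\BZ_p[\zeta]$. Moreover $J_s$ has good reduction outside $p$, being a quotient of the Jacobian of $X$. It follows that all $p$-power division points of rational points of $J_s$ are defined over $M$.

Thus $R\in J_s(M)$. As $R$ is fixed by the inertia group, it is rational.
\end{proof}

\begin{prop}\label{prop:key}
Let $R\in J_s(\BQ)$ and let $r\geq 0$ be an integer. If $\int_R\omega_i\in p^r\BZ_p$ for all $i\in I_s$, then
$$\int_R\eta_s\in p^{r+1}\BZ_p .$$
\end{prop}

\begin{proof}
By Lemma \ref{lem:surj} there is a divisor $B$ of degree $0$ supported on $V(\BQ_p^{\ur})$ with $\int_B\omega_i=p^{-r}\int_R\omega_i$ for all $i$. Then $p^r[B]-R$ is torsion, say of order $p^nm$ with $p\nmid m$. So $p^{n+r}[mB]=p^nmR$ is rational, and by Lemma \ref{lem:sat} the class $[mB]$ is rational. In particular $m(\sigma B-B)$ is principal. By Lemma \ref{lem:h} we have $m(h(B)^p-h(B))=0$. Now (\ref{eq:h}) shows that $p^{-r}\int_R\eta_s=\int_B\eta_s$ is divisible by $p$.
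\end{proof}

\section{Expansions on the Fermat curve}\label{sec:exp}

We now let $s$ vary.

\subsection{The action of $S_3$}

The expression
$$\Omega=\frac{\rd\log(y/z)}{x^p}=\frac{\rd\log(z/x)}{y^p}=\frac{\rd\log(x/y)}{z^p}$$
is alternating in $x,y,z$. Let $\Lambda\subset H^0(X,\Omega^1)\otimes\BQ_p$ be the $\BZ_p$-module spanned by the differentials $x^iy^jz^l\,\Omega$ with $i,j,l\geq 1$ and $i+j+l=p$. It is stable under $S_3$. By (\ref{eq:pullback}) we have $x^iy^jz^l\,\Omega=(-1)^{l+1}\pi_s^*\omega_i$, where $s\equiv j/i$ modulo $p$.

\begin{lem}\label{lem:equiv}
Let $\gamma\in S_3$ and put $s'=\gamma^{-1}(s)$. Then
$$\gamma^*\pi_s^*\eta_s\equiv\frac{\rd s'}{\rd s}\,\pi_{s'}^*\eta_{s'}\pmod{p\Lambda}.$$
\end{lem}

\begin{proof}
Modulo $p$ we have $s+1\equiv(i+j)/i$ and $(i+j-1)!\,l!\equiv(-1)^{l+1}$. So (\ref{eq:eta}) becomes
$$\pi_s^*\eta_s\equiv\sum_{\substack{i,j,l\geq 1,\ i+j+l=p\\ j\equiv si\ (\mathrm{mod}\ p)}}\frac{i^2}{i!\,j!\,l!}\,x^iy^jz^l\,\Omega \pmod{p\Lambda}.$$
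The transposition $(x\,y)$ turns this sum into $-s^{-2}$ times the sum for $1/s$. The transposition $(y\,z)$ turns it into $-1$ times the sum for $-1-s$. These two transpositions generate $S_3$.
\end{proof}

\subsection{Taylor coefficients}

For $u\in\BP^1(k)$ let $X_u$ be the set of points of $X(\overline{\BQ}_p)$ that reduce to $u$ and are defined over an extension of $\BQ_p^{\ur}$ of degree less than $p-1$.

\begin{prop}\label{prop:exp}
Suppose that $X_u$ is not empty. Then there is an injective function
$$\alpha:X_u\rightarrow\{t\in\overline{\BQ}_p:\ v(t)>1/(p-1)\},$$
commuting with the inertia group, which has the following properties.
\begin{enumerate}
\item[$(a)$] Let $s\in\{1,\cdots,p-2\}$ with $s\neq u$, and let $\omega$ be a $\BZ_p$-linear combination of the $\omega_i$ $(i\in I_s)$. Then there exist $e_n(\omega)\in W$ $(n\geq 1)$ such that for all $P,P'\in X_u$
$$\int_{\pi_s(P)-\pi_s(P')}\omega=\sum_{n\geq 1}e_n(\omega)\,\frac{\alpha(P)^n-\alpha(P')^n}{n!}.$$
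\item[$(b)$] For $1\leq n\leq(p-1)/2$ there is a rational function $\Psi_{u,n}\in k(S)$ such that $e_n(\eta_s)$ reduces to $\Psi_{u,n}(s)$ for all $s$ as in $(a)$. The differential $\Psi_{u,n}(S)\,\rd S$ on $\BP^1$ has no pole other than $S=u$. The order of this pole is exactly
$$2n+1\ \text{ if } u\notin\BP^1(\BF_p),\qquad n+1\ \text{ if } u\in\BP^1(\BF_p).$$
\end{enumerate}
\end{prop}

\begin{proof}
Recall that the series $\sum e_n\alpha^n/n!$ with $e_n\in W$ form a ring which contains $W[[\alpha]]$. This ring is stable under the substitution of any of its elements without constant term.

\emph{The case $u\notin\Sigma$.} We use the chart $z=-1$. Let $x_0,y_0\in W$ be liftings of the coordinates of the point $u$. For a point $(x,y)$ of $X_u$ the valuations of $x/x_0-1$ and $y/y_0-1$ exceed $1/(p-1)$. So we can write $x=x_0\exp(\alpha)$ and $y=y_0\exp(\beta)$ with $v(\alpha),v(\beta)>1/(p-1)$. From $x^p+y^p=1$ we get $v(x_0^p+y_0^p-1)>1$, that is,
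\begin{equation}\label{eq:local}
x_0^p+y_0^p\equiv 1\pmod{p^2}.
\end{equation}
After changing $y_0$ by a multiple of $p$ we may thus assume that $x_0^p+y_0^p=1$. Then
$$\beta=\frac1p\log\Big(1-\frac{x_0^p}{y_0^p}\big(\exp(p\alpha)-1\big)\Big).$$
In particular $\alpha$ is injective on $X_u$. The right hand side is a series in $\alpha W[[\alpha]]$, congruent to $-u^{-p}\alpha$ modulo $p$.

Put $Q_0=\pi_s(x_0,y_0)$ and $Y_0=x_0y_0^s$. As $s\neq u$, the set $\pi_s(X_u)$ lies in the residue disc of $Q_0$ in $V$, on which $Y/Y_0-1$ is a parameter. By Proposition \ref{prop:AS} the integral $\Phi$ of $\omega$ is a power series in this parameter with coefficients in $W$. Put $\vartheta=Y\frac{\rd}{\rd Y}$. Since $Y=Y_0\exp(\alpha+s\beta)$, we have
$$\Phi\circ\pi_s=\sum_{n\geq 0}(\vartheta^n\Phi)(Q_0)\,\frac{(\alpha+s\beta)^n}{n!},$$
which proves (a). For $\omega=\eta_s$ we have $\overline{\Phi}=G-G^p$, and $\vartheta$ kills $G^p$. So for $1\leq n<p$ the reduction of $e_n(\eta_s)$ is $(1-su^{-p})^n(\vartheta^nG)(u)$.

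By (\ref{eq:G-u}), for any polynomial $\mu(u)$ we have
$$\vartheta\Big(\frac{\mu(u)}{(u-s)^{m}}\Big)=u(1+u)\Big(\frac{m\,\mu(u)}{(u-s)^{m+2}}-\frac{\mu'(u)}{(u-s)^{m+1}}\Big).$$
By induction, $\vartheta^nG=\sum_{m=n+2}^{2n+1}\mu_{n,m}(u)(u-s)^{-m}$, where the polynomials $\mu_{n,m}$ do not depend on $s$, and
$$\mu_{n,2n+1}(u)=1\cdot 3\cdots(2n-1)\cdot u^n(1+u)^n .$$
This last value is non-zero for $n\leq(p-1)/2$. We put
$$\Psi_{u,n}(S)=(1-Su^{-p})^n\sum_{m=n+2}^{2n+1}\frac{\mu_{n,m}(u)}{(u-S)^m}.$$
This function vanishes to order at least $2$ at $S=\infty$, so $\Psi_{u,n}\,\rd S$ is regular there. The factor $1-Su^{-p}$ vanishes at $S=u$ if and only if $u\in\BF_p$. This proves (b).

\emph{The case $u=\infty$.} In the same chart we take $\alpha=x$. As $v(x)>1/(p-1)$, the binomial series $(1-x^p)^{1/p}$ converges. It equals $y$, because an extension of $\BQ_p^{\ur}$ of degree less than $p-1$ does not contain $\zeta$. So $\alpha$ is injective. By (\ref{eq:pullback}) the analytic function $\Phi_i\circ\pi_s$ of $x$ is
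$$\sum_{m\geq 0}(-1)^m\binom{j/p-1}{m}\frac{x^{i+pm}}{i+pm}.$$
The coefficient of $x^{i+pm}$ has valuation $-m-v(m!)=-v((i+pm)!)$, which gives (a).

We have $Y\equiv x$ modulo $x^{p+1}$. So for $1\leq n<p$ the reduction of $e_n(\eta_s)/n!$ is the coefficient of $Y^n$ in $G-G^p$, which is
$$\frac{1}{s+1}\binom{(s+1)n}{n}=\binom{(s+1)n-1}{n-1}.$$
Thus we may take $\Psi_{\infty,n}(S)=n!\binom{(S+1)n-1}{n-1}$. This is a polynomial of degree exactly $n-1$, so $\Psi_{\infty,n}\,\rd S$ has a pole of order $n+1$ at $\infty$ and no other pole.

\emph{The cases $u=0$ and $u=-1$.} Choose $\gamma\in S_3$ with $\gamma(\infty)=u$, and transport $\alpha$ from $X_\infty$ to $X_u$ by $\gamma$. By the previous case the integral of any element of $\Lambda$ has an expansion as in (a) on $X_\infty$. As $\Lambda$ is stable under $\gamma$, (a) holds on $X_u$. By Lemma \ref{lem:equiv}, (b) holds with $\Psi_{u,n}\,\rd S=(\gamma^{-1})^*(\Psi_{\infty,n}\,\rd S)$.
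\end{proof}

\begin{rem}\label{rem:root}
In (\ref{eq:local}) we may take $x_0=1/(1+u_0)$ and $y_0=u_0/(1+u_0)$, where $u_0\in W$ lifts $u$. Hence, if $u\notin\Sigma$ and $X_u$ is not empty, then $\phi(u)=0$.
\end{rem}

\section{Injectivity of the reduction map}\label{sec:inj}

For an effective divisor $\Delta=\sum_u m_u[u]$ on $\BP^1_k$ we put
$$\|\Delta\|=\sum_{u\notin\Sigma,\ m_u>0}(2m_u+1)+\sum_{u\in\Sigma,\ m_u>0}(m_u+1).$$
Note that $\|\Delta\|\leq 3\deg\Delta$.

\begin{thm}\label{thm:inj}
Let $D$ and $\tilde D$ be effective $\BQ$-rational divisors on $X$ with the same reduction $\Delta=\sum_u m_u[u]$. Assume that $m_u\leq(p-1)/2$ for all $u$ and that $\|\Delta\|<p$. Then $D=\tilde D$.
\end{thm}

\begin{proof}
Let $u$ be in the support of $\Delta$, and let $D_u$ and $\tilde D_u$ be the parts of $D$ and $\tilde D$ that reduce to $u$. They have degree $m_u$ and are stable under the inertia group. So they are supported on $X_u$. With $\alpha$ as in Proposition \ref{prop:exp} we put
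$$A_u(T)=\prod_{P\in D_u}(1-\alpha(P)T),\qquad \tilde A_u(T)=\prod_{P\in\tilde D_u}(1-\alpha(P)T),$$
the points being counted with multiplicities. These polynomials lie in $1+pTW[T]$ and have degree at most $m_u$.

Suppose that $D\neq\tilde D$. Since $\alpha$ is injective, $A_u\neq\tilde A_u$ for some $u$. Let $r\geq 1$ be the largest integer such that, for every $u$, we can write
$$\tilde A_u=A_u+p^rE_u,\qquad E_u\in TW[T].$$
Put
$$\tau_{u,n}=\sum_{P\in D_u}\alpha(P)^n-\sum_{P\in\tilde D_u}\alpha(P)^n\in W .$$
Then
\begin{equation}\label{eq:newton}
\sum_{n\geq 1}\tau_{u,n}T^n=T\frac{\rd}{\rd T}\log\frac{\tilde A_u}{A_u}=p^r\,\frac{A_u}{\tilde A_u}\cdot T\frac{\rd}{\rd T}\Big(\frac{E_u}{A_u}\Big).
\end{equation}
Modulo $p^{r+1}$ the right hand side is $p^rT\frac{\rd E_u}{\rd T}$. For $1\leq n\leq m_u$ let $\delta_{u,n}\in k$ be the reduction of $p^{-r}\tau_{u,n}/n!$. As $\deg E_u\leq m_u<p$, the maximality of $r$ shows that the $\delta_{u,n}$ are not all zero.

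We claim that
\begin{equation}\label{eq:tail}
\tau_{u,n}/n!\in p^{r+1}W\qquad\text{for } n>m_u .
\end{equation}
Indeed, the coefficient of $T^n$ has valuation at least $n/m_u$ in each of $A_u^{\pm1}$ and $\tilde A_u^{\pm1}$, and at least $n/m_u-1$ in $E_u$. So (\ref{eq:newton}) gives $v(\tau_{u,n})\geq r+n/m_u-1$. If $m_u<n<p$, then $n/m_u-1>0=v(n!)$. If $n\geq p$, then
$$\frac{n}{m_u}-1\geq\frac{2n}{p-1}-1>\frac{n-1}{p-1}\geq v(n!).$$
In both cases $v(\tau_{u,n}/n!)>r$. As this valuation is an integer, (\ref{eq:tail}) follows.

Consider the differential
$$\Psi=\sum_u\sum_{n=1}^{m_u}\delta_{u,n}\Psi_{u,n}(S)\,\rd S$$
on $\BP^1_k$. By Proposition \ref{prop:exp} (b), the terms attached to different $u$ have their poles at different points, and for a fixed $u$ the orders of the poles are distinct. Hence $\Psi\neq 0$.

Let $s\in\{1,\cdots,p-2\}$ be outside the support of $\Delta$, and let $R\in J_s(\BQ)$ be the class of $\pi_{s*}(D-\tilde D)$. For $\omega=\omega_i$ or $\omega=\eta_s$, Proposition \ref{prop:exp} (a) gives
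$$\int_R\omega=\sum_u\sum_{n\geq 1}e_n(\omega)\,\frac{\tau_{u,n}}{n!},$$
where the $e_n(\omega)$ depend on $u$. So all the $\int_R\omega_i$ are divisible by $p^r$. By (\ref{eq:tail}) and Proposition \ref{prop:exp} (b), the reduction of $p^{-r}\int_R\eta_s$ is $\sum_{u,n}\delta_{u,n}\Psi_{u,n}(s)$. By Proposition \ref{prop:key} this is zero. In other words, $\Psi$ vanishes at $s$.

Let $\nu$ be the number of points of $\BP^1(\BF_p)\setminus\Sigma$ in the support of $\Delta$. We have found $p-2-\nu$ zeros of $\Psi$. A non-zero differential on $\BP^1$ has degree $-2$, so $\Psi$ has at least $p-\nu$ poles, counted with multiplicities. Using Proposition \ref{prop:exp} (b) once more, we obtain
$$p\leq\nu+\sum_{u\notin\BP^1(\BF_p)}(2m_u+1)+\sum_{u\in\BP^1(\BF_p)}(m_u+1),$$
where the sums run over the support of $\Delta$. Since $m+2\leq 2m+1$ for $m\geq 1$, the right hand side is at most $\|\Delta\|$. This contradicts our assumption.
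\end{proof}

\section{Symmetry of the reduction}\label{sec:sym}

The following argument is the method of logarithmic derivatives that Kummer and Mirimanoff used for the first case of Fermat's Last Theorem. We apply it to a norm, so that only the class group of $\BQ(\zeta)$ intervenes.

\begin{prop}\label{prop:sym}
Let $P=(x:y:z)$ be a point of $X$ of degree $d\leq(p-2)/3$ with $xyz\neq 0$. Let $D$ be the sum of its Galois conjugates, and write $\overline{D}=\sum_u m_u[u]$. Then $m_{\gamma(u)}=m_u$ for all $\gamma\in S_3$ and all $u\notin\Sigma$.
\end{prop}

\begin{proof}
As we may permute the coordinates of $P$, it suffices to show that $m_{1/u}=m_u$ for $u\notin\Sigma$. Put $t=y/x$ and
$$f(Z)=\prod_{Q\in D}(1+t(Q)Z)\in\BQ[Z],\qquad \kappa=\frac{f(\zeta)}{f(\zeta^{-1})}\in\BQ(\zeta)^\times .$$
Thus $\kappa$ is the norm of $(x+\zeta y)/(x+\zeta^{-1}y)$ from $\BQ(P)\otimes\BQ(\zeta)$ to $\BQ(\zeta)$.

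Let $\mathfrak{q}$ be a prime of $\BQ(P)\otimes\BQ(\zeta)$ not above $p$. Scale the coordinates so that $x$ and $y$ are integral at $\mathfrak{q}$ and not both divisible by it. Then at most one of the $p$ factors $x+\zeta^ny$ of $-z^p$ is divisible by $\mathfrak{q}$. So the $\mathfrak{q}$-adic valuation of each factor is a multiple of $p$. Moreover $\kappa$ is a unit at $1-\zeta$, since $f(\zeta)$ and $f(\zeta^{-1})$ are conjugate. Hence $(\kappa)$ is the $p$th power of a fractional ideal prime to $p$.

As $p$ is regular, $\kappa=\epsilon\lambda^p$ with $\epsilon$ a unit and $\lambda$ prime to $p$. Let $c$ denote complex conjugation. Then $\kappa^c=\kappa^{-1}$, the quotient $\epsilon/\epsilon^c$ is a power of $\zeta$, and $\lambda/\lambda^c\equiv 1$ modulo $1-\zeta$. Therefore $\kappa^2=\kappa/\kappa^c$ is congruent to a power of $\zeta$ modulo $p$.

We now compute $\kappa$ modulo $p$. Each $Q\in D$ is defined over an extension of $\BQ_p$ of degree at most $d$. Suppose that $Q$ reduces to $-1$. Then $v(1+t)\geq 1/d>1/(p-1)$ at $Q$, so $v(1+\zeta^nt)=1/(p-1)$ for $p\nmid n$. From $\prod_n(1+\zeta^nt)=-(z/x)^p$ we get $v(1+t)\geq p/d-1>2$. Hence
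$$\frac{1+\zeta\, t(Q)}{1+\zeta^{-1}t(Q)}\equiv\frac{1-\zeta}{1-\zeta^{-1}}=-\zeta\pmod p .$$
The other points of $D$ give a factor of $f$ in $\BQ_p[Z]$. After scaling, this factor lies in $\BZ_p[Z]$ and reduces to $Z^{m_\infty}\prod_{u\notin\Sigma}(1+uZ)^{m_u}$, which does not vanish at $Z=1$. As $\BZ_p[\zeta]/(p)=\BF_p[Z]/(Z-1)^{p-1}$, we conclude that for some integer $l$ the function
$$\varrho(Z)=Z^l\prod_{u\notin\Sigma}\Big(\frac{1+uZ}{Z+u}\Big)^{2m_u}$$
is congruent to $1$ modulo $(Z-1)^{p-1}$.

So $\rd\varrho/\varrho$ vanishes to order at least $p-2$ at $Z=1$. It has at most $2d+2$ poles, all simple. If it were non-zero, it would have at most $2d<p-2$ zeros. Thus $\rd\varrho/\varrho=0$. Its residue at $Z=-u$ is $2(m_{1/u}-m_u)$, so $m_{1/u}\equiv m_u$ modulo $p$. Both numbers lie between $0$ and $d$, so they are equal.
\end{proof}

\section{The proof of Theorem \ref{thm:main}}\label{sec:main}

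Let $P=(x:y:z)$ be as in Theorem \ref{thm:main}. The points of $X$ with $xyz=0$ other than $c_\infty,c_0,c_{-1}$ have degree $p-1$. Hence $xyz\neq 0$. Let $D$ be the sum of the Galois conjugates of $P$, and write $\overline{D}=\sum_u m_u[u]$.

Let $\gamma$ be the transposition $(x\,y)$. It exchanges $c_0$ and $c_\infty$, and fixes $c_{-1}$. We show that $\gamma D=D$. Replacing $P$ by $\gamma P$ if necessary, we may assume that $m_\infty\geq m_0$. Put
$$D_1=D+(m_\infty-m_0)\,c_0 .$$
By Proposition \ref{prop:sym} the rational divisors $D_1$ and $\gamma D_1$ have the same reduction $\Delta$. All multiplicities of $\Delta$ are at most $d$. If $m_\infty=0$, then $\|\Delta\|\leq 3d$. If $m_\infty\geq 1$, then
$$\|\Delta\|\leq 3(d-m_0-m_\infty)+2(m_\infty+1)\leq 3d+1 .$$
In both cases $\|\Delta\|<p$, and Theorem \ref{thm:inj} gives $\gamma D_1=D_1$. Comparing the parts supported where $xyz\neq 0$, we get $\gamma D=D$.

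The same argument applies to the points obtained from $P$ by permuting the coordinates. So $D$ is stable under every transposition, and hence under $S_3$. Thus $S_3$ acts on the closed point $\mathrm{Spec}\,\BQ(P)$ of $X$. If this action were not faithful, its kernel would contain the $3$-cycles. But the only points of $X$ fixed by a $3$-cycle are $(1:\rho:\rho^2)$ and $(1:\rho^2:\rho)$, which are trivial. So $S_3$ embeds in the automorphism group of $\BQ(P)$, and $6$ divides $d$. This proves (a).

Suppose that $\overline{D}$ is supported on $\Sigma\cup\{\bar\rho,\bar\rho^2\}$. By (a) we have $m_{\bar\rho}=m_{\bar\rho^2}$. Then
$$\tilde D=m_\infty c_\infty+m_0c_0+m_{-1}c_{-1}+m_{\bar\rho}\big((1:\rho:\rho^2)+(1:\rho^2:\rho)\big)$$
is an effective rational divisor with the same reduction as $D$, and $\|\overline{D}\|\leq 3d<p$. By Theorem \ref{thm:inj} we get $D=\tilde D$, which is impossible since $P$ is non-trivial. So some conjugate of $P$ reduces to a point $u\notin\Sigma\cup\{\bar\rho,\bar\rho^2\}$. This $u$ lies in a residue field of $\BQ(P)$ above $p$, and $\phi(u)=0$ by Remark \ref{rem:root}. This proves (b). \qed

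\medskip

\noindent\emph{Proof of Corollary \ref{cor:main}.} Let $P\in X(K)$ be non-trivial. By Theorem \ref{thm:main} the group $S_3$ acts faithfully on the subfield $\BQ(P)$ of $K$. So $6$ divides $[K:\BQ]$, and $K$ is not abelian over $\BQ$. Finally, the fixed field of a transposition in $\BQ(P)$ is a subfield of $K$ different from $\BQ$ and from $K$. \qed

\begin{thebibliography}{99}

\bibitem{BLR} S. Bosch, W. L\"utkebohmert, M. Raynaud, {\it N\'eron models}. Springer-Verlag, Berlin, 1990.

\bibitem{Col} R. Coleman, {\it Effective Chabauty}. Duke Math. J. 52 (1985), 765-770.

\bibitem{DK} O. Debarre, M. Klassen, {\it Points of low degree on smooth plane curves}. J. Reine Angew. Math. 446 (1994), 81-87.

\bibitem{Fad} D. K. Faddeev, {\it Invariants of divisor classes for the curves $x^k(1-x)=y^l$ in an $l$-adic cyclotomic field}. Trudy Mat. Inst. Steklov. 64 (1961), 284-293.

\bibitem{FS} N. Freitas, S. Siksek, {\it The asymptotic Fermat's Last Theorem for five-sixths of real quadratic fields}. Compos. Math. 151 (2015), 1395-1415.

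\bibitem{GR} B. Gross, D. Rohrlich, {\it Some results on the Mordell-Weil group of the Jacobian of the Fermat curve}. Invent. Math. 44 (1978), 201-224.

\bibitem{HP} F. Hao, C. Parry, {\it The Fermat equation over quadratic fields}. J. Number Theory 19 (1984), 115-130.

\bibitem{Kam} S. Kamienny, {\it Torsion points on elliptic curves and $q$-coefficients of modular forms}. Invent. Math. 109 (1992), 221-229.

\bibitem{KS} M. Khawaja, S. Siksek, {\it The modular approach to Diophantine equations over totally real fields}. arXiv:2401.03099.

\bibitem{KT} M. Klassen, P. Tzermias, {\it Algebraic points of low degree on the Fermat quintic}. Acta Arith. 82 (1997), 393-401.

\bibitem{Kum} E. E. Kummer, {\it Allgemeiner Beweis des Fermatschen Satzes, da\ss\ die Gleichung $x^\lambda+y^\lambda=z^\lambda$ durch ganze Zahlen unl\"osbar ist \dots}. J. Reine Angew. Math. 40 (1850), 130-138.

\bibitem{Mc92} W. McCallum, {\it The arithmetic of Fermat curves}. Math. Ann. 294 (1992), 503-511.

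\bibitem{Mc94} W. McCallum, {\it On the method of Coleman and Chabauty}. Math. Ann. 299 (1994), 565-596.

\bibitem{MT} W. McCallum, P. Tzermias, {\it On Shafarevich-Tate groups and the arithmetic of Fermat curves}. arXiv:math/0210483.

\bibitem{Sik} S. Siksek, {\it Chabauty for symmetric powers of curves}. Algebra Number Theory 3 (2009), 209-236.

\bibitem{Tz} P. Tzermias, {\it Algebraic points of low degree on the Fermat curve of degree seven}. Manuscripta Math. 97 (1998), 483-488.

\end{thebibliography}
\end{document}
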